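# The Jörgens–Calabi–Pogorelov and Caffarelli–Li theorems for all Hessian quotient equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0\le l<k\le n$. We prove that every convex entire viscosity solution of $\sigma_k(D^2u)/\sigma_l(D^2u)=1$ is a quadratic polynomial. For $n\ge3$, every locally convex solution in an exterior domain equals a quadratic polynomial up to $O(|x|^{2-n})$. No growth condition is assumed. We also prove that strictly convex viscosity solutions are real analytic.

## 1. Introduction

We study
$$\sigma_k(D^2u)/\sigma_l(D^2u)=1,\qquad 0\le l<k\le n. \tag{1}$$
Jiang, Li and Li [JLL] solved the exterior Dirichlet problem for such equations with *prescribed* quadratic behaviour at infinity. We ask the converse question: must every convex solution behave in this way?

**Previous results.** Without growth assumptions, convex classical entire solutions were known to be quadratic in these cases:

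- $l=0$. This is due to Jörgens, Calabi and Pogorelov for $k=n$, to Chang–Yuan [CY] for $k=2$, and to Zhou–Zhu [ZZ] for $3\le k\le n-1$.
- $k=n$, by Cao–Jiang [CJ], answering a question of Bao–Chen–Guan–Ji [BCGJ].
- $k-l\le2$, by Qiu–Yan–Zhou–Zhu [QYZZ], extending Shankar–Yuan [SY]. Here semiconvexity suffices.

This leaves the whole range $l\ge1$, $l+3\le k\le n-1$.

In exterior domains, quadratic asymptotics were proved for the Monge–Ampère equation by Caffarelli–Li [CL], and for $\sigma_2$, $\sigma_n/\sigma_{n-1}$ and special Lagrangian equations by Li–Li–Yuan [LLY]. Pogorelov-type estimates are known for $l=0$ [CW] and $k=n$ [LT], and interior Hessian estimates for $k-l\le2$ [LW, DZ].

**New results.** The following hold for all $0\le l<k\le n$.

**Theorem 1.** *Every convex viscosity solution of (1) in $\mathbb R^n$ is a quadratic polynomial.*

**Theorem 2.** *Let $n\ge3$, and let $u$ be a locally convex viscosity solution of (1) outside a compact set. Then $u$ is real analytic outside a ball, and there is a convex quadratic polynomial $Q$ solving (1) with*
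$$u=Q+O(|x|^{2-n}).$$
*If $D^2Q$ is singular, then $u=Q$ outside a ball.*

**Theorem 3.** *Every strictly convex viscosity solution of (1) in an open convex set is real analytic.*

Theorem 1 settles all remaining cases, and its proof does not use the known ones. To my knowledge, Theorem 3 is new in the same range, and Theorem 2 is new already for $\sigma_k=1$ with $3\le k\le n-1$.

**Method and credit.** The idea of [JLL] is to compare a solution with barriers adapted to an ellipsoid, using homogeneity to make the comparison strict. A similar use of homogeneity appears in Step 4 of Section 5, and a similar generalized symmetric barrier at the end of Section 6.

Here the ellipsoid is unknown, and it may degenerate as the scale changes. The main new device is the clipped Hessian $H(M)$ of Section 3. In the coordinates it defines, (1) stays uniformly elliptic even when some eigenvalues tend to $0$ and others to $\infty$.

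Several other ideas are borrowed.

- Limit equations, dimension reduction and Savin's perturbation theory [S] are used in [ZZ, QYZZ], and the constant rank theorem [BG] in [ZZ].
- Our envelope is the Legendre–Lewy transform of [CY, SY]. Its polynomial form and Lemma 2(d) have counterparts for a fixed equation in [QYZZ].
- The normalization of sections and the Monge–Ampère corrector in Section 5 follow Caffarelli–Gutiérrez [CG].

**Conventions.** Put $m=k-l$ and $f=(\sigma_k/\sigma_l)^{1/m}$. On $\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$ the function $f$ is analytic, concave and $1$-homogeneous, and $Df>0$ [T]. A viscosity solution satisfies $f(D^2\psi(x))\ge1$ (resp. $\le1$) whenever $\psi\in C^2$ touches it from above (resp. below) at $x$ and $D^2\psi(x)\in\Gamma_k$.

Eigenvalues are ordered $\mu_1\ge\dots\ge\mu_n$, and $|M|$ is the operator norm. The sign $\approx$ means comparability up to constants. For $M>0$,
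$$\sigma_j(M)\approx\mu_1\cdots\mu_j,\qquad f(M)^m\approx\mu_{l+1}\cdots\mu_k. \tag{2}$$
The operator $1/f(M^{-1})$ is the one with indices $(n-l,n-k)$ in place of $(k,l)$. So every statement below has a *dual* under the Legendre transform $v\mapsto v^*$.

We use standard convex analysis [RW], uniformly elliptic theory [CC], and the basic theory of Monge–Ampère measures [G].

## 2. Convex functions and degenerate forms

A convex function will be a proper lower semicontinuous convex $v:\mathbb R^n\to(-\infty,\infty]$. Its Moreau envelope
$$w_v(y)=\min_x\{v(x)+\tfrac12|x-y|^2\}$$
satisfies $0\le D^2w_v\le I$ and
$$\tfrac12|y|^2-w_v=w_{v^*}=(v+\tfrac12|x|^2)^*.$$
Thus $v\le v'$ if and only if $w_v\le w_{v'}$. The graph $G_v=\{(x,p):p\in\partial v(x)\}$ is parametrized by $y=x+p\in\mathbb R^n$, with $p=Dw_v(y)$.

We write $v_j\to v$ if $w_{v_j}\to w_v$ locally uniformly. This is epi-convergence. It implies locally uniform convergence in the interior of $\operatorname{dom}v$. It is preserved by Legendre transform, by invertible affine changes, and by adding finite convex quadratics. The set $\{v\ge0,\ v(0)\le1\}$ is compact.

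Call $v$ *centred* if $v\ge0=v(0)$. For $X=(x,p)\in G_v$ put
$$v_{X,r}(z)=r^{-2}\big(v(x+rz)-v(x)-r\,p\cdot z\big),\qquad v_X=v_{X,1}.$$

**Forms.** A *form* is a function $q=\frac12\sum\mu_ix_i^2$, in some orthonormal basis, with $\mu_i\in[0,\infty]$. Its envelope is $\frac12N_qy\cdot y$, where $N_q$ has eigenvalues $\mu_i/(1+\mu_i)$. Thus $N$ is a coordinate identifying the space $\mathcal Q$ of forms with $\{0\le N\le I\}$.

Distances in $\mathcal Q$, and expressions such as $\operatorname{dist}(D^2w,E)$ for $E\subset\mathcal Q$, refer to $N$. Multiples, homogeneity and concavity refer to $q$. A finite form is identified with its Hessian. It is *definite* if that Hessian is positive definite.

For $T\in GL_n$, the map $q\mapsto q\circ T$ reads
$$N\mapsto T^{\mathsf T}NZ^{-1},\qquad Z=T^{-1}(I-N)+T^{\mathsf T}N. \tag{3}$$
The matrix $Z$ is invertible on $\mathcal Q$, because $(I-N)y\cdot Ny\ge0$. So (3) is analytic near $\mathcal Q$. Its differential is the congruence $\xi\mapsto Z^{-\mathsf T}\xi Z^{-1}$.

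**Lifting.** If definite forms $q_j$ tend to $q$ and $q'\le q$, then there are definite $q_j'\le q_j$ tending to $q'$. Indeed, write $N_{q'}=N_q^{1/2}PN_q^{1/2}$ with $0\le P\le I$, and use $N_{q_j}^{1/2}P_jN_{q_j}^{1/2}$ with $0<P_j\le I$ and $P_j\to P$. By duality the same holds with $\ge$.

**Faces.** Let $V(v)$ be the span of $\operatorname{dom}v_X$, and let $K(v)\subset V(v)$ be the space of translations preserving $v_X$. Neither depends on $X$. Put
$$Y(v)=V(v)\cap K(v)^\perp,\qquad d(v)=\dim Y(v)=d(v^*).$$
A centred $v$ is determined by $V$, $K$ and $\bar v=v|_Y$. The domains of $\bar v$ and $\bar v^*$ have interior in $Y$. On centred functions $d$ is lower semicontinuous, and $V,K$ converge along a convergent sequence if $d$ does not drop in the limit.

The *face* of $v$ is the set of forms with the same $V$ and $K$. We identify it with the positive definite matrices on $Y$. Two forms lie in the same face exactly when they are comparable.

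## 3. A compact family of equations

For $M\ge0$ with $\mu_k>0$, let $H(M)$ have the same eigenvectors as $M$ and eigenvalues
$$b_i=\min\{\max\{\mu_i,\mu_k\},\mu_{l+1}\}.$$
This definition is self-dual. The matrix $H(M)$ is within a factor $2$ of
$$\tilde H(M)=\big((M+\mu_kI)^{-1}+\mu_{l+1}^{-1}I\big)^{-1},$$
which is monotone and $1$-homogeneous in $M$. For definite $M,M'$ we deduce
$$M'\le LM\ \Longrightarrow\ H(M')\le4L\,H(M), \tag{4}$$
$$M'\le LM,\quad f(M')\ge f(M)/L\ \Longrightarrow\ H(M')\approx_L H(M). \tag{5}$$
For (5), note that (2) gives $\mu_i'\approx_L\mu_i$ for $l<i\le k$. Hence $\det H(M')\approx_L\det H(M)$, and (4) finishes the proof.

For $A\in GL_n$ and definite $q$, put
$$f_A(q)=f(q\circ A^{-1}),\qquad H_A(q)=H(q\circ A^{-1})\circ A.$$
Let $E_A\subset\mathcal Q$ be the closure of $\{f_A=1\}$.

**Lemma 1.** *For each $\Lambda\geq1$ there are $\rho,C>0$ with the following property. Suppose $q$ is definite, and $f_A(q)$ and the eigenvalues of $H_A(q)$ lie in $[1/\Lambda,\Lambda]$. Then:*

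- *$f_A$ extends holomorphically to the complex ball $|N-N_q|<3\rho$, with $|f_A|\le C$;*
- *$f_A\ge1/C$ and $D_Nf_A\ge I/C$ at real points of the ball;*
- *$I/C\le H_A\le CI$ at definite forms in the ball.*

*Proof.* By (3) we may assume $f_A(q)=1$ and $H_A(q)=I$. After rotations, $M=q\circ A^{-1}$ is diagonal and $A=H^{-1/2}$, where $H=H(M)$. Then $N_q=\operatorname{diag}(\nu_i)$ with $\nu_i=\mu_i/(b_i+\mu_i)$. So $\nu_i\ge\frac12$ for $i\le k$, and $\nu_i\le\frac12$ for $i>l$.

Define polynomials $P_j$ by
$$\det(I-N+sHN)=\sum_js^j\,b_1\cdots b_j\,P_j(N).$$
Expanding by rows gives
$$P_j=\sum_{|J|=j}\frac{\prod_{i\in J}b_i}{b_1\cdots b_j}\,D_J,$$
where the determinant $D_J$ takes its rows in $J$ from $N$ and the others from $I-N$. So $P_j$ has bounded coefficients. For $l\le j\le k$,
$$P_j(N_q)\ge\prod_{i\le j}\nu_i\prod_{i>j}(1-\nu_i)\ge2^{-n}.$$

If $N=N_{q'}$ with $q'$ definite, and $M'=q'\circ A^{-1}$, then
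$$\sigma_j(M')\det(I-N)=b_1\cdots b_j\,P_j(N).$$
Hence $f_A^m=b_{l+1}\cdots b_kP_k/P_l$, which gives the extension and its bounds. It also follows that $\mu_j(M')\approx b_j$ for $l<j\le k$ and $N$ near $N_q$.

By Cauchy's estimates it suffices to check ellipticity at $N_q$. Write $\sigma_{j;i}=\sigma_j|_{\mu_i=0}$. Newton's inequalities give $\sigma_{k;i}\sigma_{l-1;i}\le\frac lk\sigma_{k-1;i}\sigma_{l;i}$. Therefore
$$\frac{\partial\log f}{\partial\mu_i}\ge\frac{\sigma_{k-1;i}\,\sigma_{l;i}}{k\,\sigma_k\sigma_l}\approx\frac{\mu_{l+1}}{\max\{\mu_i,\mu_k\}\max\{\mu_i,\mu_{l+1}\}}\approx\frac{b_i}{(b_i+\mu_i)^2}.$$
The last expression is $d\nu_i/d\mu_i$ with $b_i$ fixed. So the diagonal matrix $D_Nf_A(N_q)$ is bounded below.

Finally, $\mu_j(M')\approx b_j$ for $j=l+1,k$ gives
$$H_A(q')\approx\big((q'+D_1)^*+D_2\big)^*,\qquad D_1=b_kH^{-1},\quad D_2=H/b_{l+1}.$$
The right side is a continuous $\mathcal Q$-valued function on the compact set $\{q'\in\mathcal Q,\ 0\le D_1,D_2\le I\}$. At $q'=q$ it lies between $I/2$ and $2I$. Uniform continuity completes the proof. ∎

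Let $\mathcal E$ be the Hausdorff closure of $\{E_A:A\in GL_n\}$. It is compact. Each $E\in\mathcal E$ is *order-convex*:
$$q^-\le q\le q^+,\quad q^\pm\in E\ \Longrightarrow\ q\in E. \tag{6}$$
Indeed, if $E=\lim E_{A_j}$, lifting gives two sequences of definite forms tending to $q$, one with $f_{A_j}\ge1$ and one with $f_{A_j}\le1$. Apply the intermediate value theorem on the segments joining them.

Let $\mathcal R_\Lambda\subset\mathcal E\times\mathcal Q$ be the closure of
$$\{(E_A,q):\ q\text{ definite},\ f_A(q)=1,\ I/\Lambda\le H_A(q)\le\Lambda I\}.$$
Call $q$ *regular for $E$* if $(E,q)\in\mathcal R_\Lambda$ for some $\Lambda$. This notion is invariant under linear changes. Every pair in $\mathcal R_\Lambda$ is carried into $\mathcal R_1$ by some $T$ with $|T^{\pm1}|\le\sqrt\Lambda$.

**Lemma 2.** *Let $(E,q)=\lim(E_{A_j},q_j)\in\mathcal R_\Lambda$, with a sequence as in the definition. There are an open set $U\subset\mathcal Q$, which is a union of faces and contains all forms within $\rho$ of $q$, and a continuous $1$-homogeneous $\Phi:U\to(0,\infty)$, with the following properties. Constants depend only on $n,\Lambda$ and, in (c), on $L$.*

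*(a) $E\cap U=\{\Phi=1\}$, and this set consists of regular forms. On each face in $U$, $\Phi$ is nondecreasing and concave. The function $1/\Phi(M^{-1})$ is concave on definite forms.*

*(b) $\Phi$ extends analytically to $|N-N_q|\le\rho$, with uniform derivative bounds and $D\Phi\ge I/C$.*

*(c) Let $q'\in E$. Suppose that $|N_{q'}-N_q|\le\rho$, or $q'\le Lq$, or $q\le Lq'$. Then $(E,q')\in\mathcal R_{\Lambda'}$. More precisely, if definite $q_j'\in E_{A_j}$ tend to $q'$, then $I/\Lambda'\le H_{A_j}(q_j')\le\Lambda'I$ for large $j$.*

*(d) For Pucci operators $\mathcal M^\pm$ with uniform constants, $\mathcal M^-(N-N_q)\le0\le\mathcal M^+(N-N_q)$ for all $N\in E$.*

*Proof.* Let $U$ consist of the limits of sequences of definite forms along which $f_{A_j}^{\pm1}$ and $H_{A_j}^{\pm1}$ stay bounded. By Lemma 1, $U$ is open, and such bounds hold along *every* definite sequence tending to a point of $U$.

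Let $q''$ be comparable to $q'\in U$, and let definite $q_j''$ tend to $q''$. Lifting gives $a_j,c_j\to q'$ with $c_j/L\le q_j''\le La_j$. By (4), $q''\in U$. So $U$ is a union of faces. In particular it contains the dense face of definite forms.

By Lemma 1 and Montel's theorem, a subsequence of $f_{A_j}$ converges near every point of $U$. Let $\Phi$ be the limit. Then (a) and (b) follow by passing to the limit. For concavity on a face, approximate $M$ by the definite form $\varepsilon^{-1}I_{V^\perp}\oplus M\oplus\varepsilon I_K$.

The first case of (c) is Lemma 1. If $q'\le Lq$, lift to $a_j\to q$ with $q_j'\le La_j$, and use Lemma 1 and (5). The third case is symmetric.

For $|N-N_q|\le\rho$, (d) follows from (b). If (d) failed uniformly for the other $N$, compactness would give a pair $(E,q)\in\mathcal R_\Lambda$ and $N\in E\setminus\{N_q\}$ with $N-N_q$ semidefinite. By (6) the segment from $N_q$ to $N$ would lie in $E$, contradicting (b). ∎

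## 4. Solutions of the limit equations

We say that $v$ has *tangent form* $q$ at $X=(x,p)$ if $v_{X,r}\to q$ as $r\to0$. Equivalently, $w_v$ has a second-order expansion at $x+p$ with Hessian $N_q$.

For $E\in\mathcal E$, call $v$ an *$E$-solution* if all its tangent forms lie in $E$. A point of $G_v$ is *regular* if it has a tangent form that is regular for $E$. These notions are invariant under $v\mapsto v_{X,r}$, under $(E,v)\mapsto(E\circ T,v\circ T)$, and under duality.

**Lemma 3.** *(a) Suppose $v_j\to v$, $E_j\to E$, and $\operatorname{dist}(D^2w_{v_j},E_j)\to0$ locally in measure. Then $v$ is an $E$-solution.*

*(b) If a finite convex $u$ is a viscosity solution of (1) near $x$, its tangent forms at points $(x,p)$ lie in $E_I$. Every finite form in $E_I$ is regular.*

*Proof.* (a) Let $w_v$ have Hessian $N$ at $y$. A quadratic with Hessian $N+\varepsilon I$ touches $w_v$ strictly from above at $y$. For large $j$, each small linear perturbation of it touches $w_{v_j}$ from above near $y$, after adding a constant. The gradients $Dw_{v_j}$ are $1$-Lipschitz, so the contact sets have measure bounded below. On them $D^2w_{v_j}\le N+\varepsilon I$ a.e.

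Letting $j\to\infty$ and $\varepsilon\to0$ gives $N^-\in E$ with $N^-\le N$. Similarly there is $N^+\in E$ with $N\le N^+$. Now use (6).

(b) Let $q$ be a tangent form, with eigenvalues $\mu_i$. Let $u_j$ be a mollification of $u$ plus $|x|^2/j$. By concavity $f(D^2u_j)\ge1$ near $x$. The argument in (a) shows that $q$ dominates an element of $E_I$.

By (6), it now suffices to find definite $M_j\to q$ with $\limsup f(M_j)\le1$. If $\mu_k=0$, use (2) and let the $k$-th eigenvalue tend to zero fast.

Suppose $\mu_k>0$. Touch $w_u$ from below by a quadratic with Hessian $N_q-\varepsilon I$. By conjugation, $u$ is touched from below at $x$ by a quadratic with Hessian
$$M_\varepsilon=((1+\varepsilon)I-N_q)^{-1}-I>-\varepsilon I.$$
Since $\mu_k>0$, we have $\sigma_j(M_\varepsilon)=(1+O(\varepsilon))\sigma_j(M_\varepsilon+\varepsilon I)$ for $j\le k$. So $M_\varepsilon\in\Gamma_k$ and $f(M_\varepsilon+\varepsilon I)\le1+O(\varepsilon)$, as required.

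The last assertion is Lemma 2(c), applied at the form $I/f(I)$. ∎

The next lemma is a version of Savin's theorem with an error term.

**Lemma 4.** *For each $\Lambda$ there are $\eta_0,C>0$ with the following property. Let $(E,q)\in\mathcal R_\Lambda$, $w=w_v$ and $\beta=\operatorname{dist}(D^2w,E)$. Suppose $|w-w_q|\le\eta\le\eta_0$ in $B_1$, modulo an affine function.*

*(a) If $\beta=0$ a.e. in $B_1$, then $w$ is analytic in $B_{1/2}$, all points there are regular, and $|D^2w-N_q|+|D^3w|\le C\eta$ there.*

*(b) If $0<s_0<1$ and $\int_{B_s}\beta^n\le\eta^ns_0s^{n-1}$ for $s_0\le s\le1$, then $|w-w_q|\le C\eta s_0^2$ in $B_{s_0}$, modulo an affine function.*

*Proof.* We first claim that there are $\theta,\delta\in(0,1)$, depending on $\Lambda$, with the following property for small $\eta$. If $\|\beta\|_{L^n(B_1)}\le\delta\eta$, then some $q'\in E$ satisfies $|N_{q'}-N_q|\le C\eta$ and
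$$|w-w_{q'}|\le\theta^{5/2}\eta\quad\text{in }B_\theta,\text{ modulo an affine function}.$$

Consider a sequence of counterexamples with $\eta_j,\delta_j\to0$. Put $\psi_j=(w_j-w_{q_j}-\text{affine})/\eta_j$ and $\epsilon_j=\beta_j/\eta_j$, so $\epsilon_j\to0$ in $L^n$. Lemma 2(d) gives
$$\mathcal M^-(D^2\psi_j)\le C\epsilon_j,\qquad\mathcal M^+(D^2\psi_j)\ge-C\epsilon_j.$$
By the Krylov–Safonov estimate we may assume $\psi_j\to\psi$ locally uniformly. We may also assume $D\Phi_j(N_{q_j})\to a>0$.

Let a quadratic $P$ touch $\psi$ strictly from above. Form contact sets $T_j$ as in Lemma 3. Almost everywhere on $T_j$ we have $D^2\psi_j\le D^2P$, hence $|D^2\psi_j|\le C_P(1+\epsilon_j)$. The area formula gives $\int_{T_j}(1+\epsilon_j)^n\ge c$, so $|T_j|$ is bounded below.

Along a subsequence, choose points of $T_j$ at which $\epsilon_j\to0$ and $D^2\psi_j\to Z\le D^2P$. Then
$$\operatorname{dist}(N_{q_j}+\eta_jZ,E_j)=o(\eta_j),\qquad\text{and hence}\qquad\operatorname{tr}(aZ)=0. \tag{7}$$
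So $\operatorname{tr}(aD^2P)\ge0$. With the symmetric argument, $\operatorname{tr}(aD^2\psi)=0$.

Thus $\psi$ is within $C\theta^3$ of its quadratic Taylor polynomial on $B_\theta$. We fix $\theta$ in advance so that $C\theta^3\le\theta^{5/2}/4$. Apply (7) with $D^2P=D^2\psi(0)+\kappa I$. It gives $|Z-D^2\psi(0)|\le C\kappa$. For small $\kappa$, a point of $E_j$ nearest to $N_{q_j}+\eta_jZ$ serves as $q'$. This contradiction proves the claim.

For (b), iterate the claim, with the $\Lambda'$ of Lemma 2(c), over the scales $\theta^i\ge s_0$. Use the flatness parameters
$$\eta_i=\eta\big(\theta^{i/2}+\delta^{-1}(s_0\theta^{-i})^{1/n}\big).$$
We have $\theta^{1/2}\eta_i\le\eta_{i+1}$ and $\sum\eta_i\le C\eta$. So all forms produced stay within $C\eta\le\rho$ of $q$, and (b) follows.

For (a), iteration without error at each point gives a $C^{2,1/2}$ bound $C\eta$ in $B_{3/4}$. Then $\Phi(D^2w)=1$ classically. Schauder estimates and analytic regularity finish the proof. ∎

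In particular, the regular points of an $E$-solution form an open set on which $w_v$ is analytic. Next we prove a constant rank statement by a partial Legendre transform (cf. [BG, GP]).

**Lemma 5.** *Let $v$ be centred, with $D^2w_v\in E$ a.e. near $0$. Suppose the origin is regular, with tangent form $q$. Then $v$ vanishes on a neighbourhood of $0$ in $K(q)$.*

*Proof.* Near $0$, $w=w_v$ is an analytic solution of $F(D^2w)=0$, where $F=1-1/\Phi$. By Lemma 2(a), $F$ is a convex function of $N^{-1}$ on $\{0<N<I\}$.

Write $y=(y',y'')\in K(q)^\perp\times K(q)$, and define locally
$$\hat w(p',y'')=\min_{y'}\{w(y',y'')-p'\cdot y'\}.$$
This function is analytic. In terms of the blocks of $N=D^2w$,
$$D^2\hat w=\begin{pmatrix}-P&R\\R^{\mathsf T}&S\end{pmatrix},\qquad P=N_{11}^{-1},\quad R=PN_{12},\quad S=N_{22}-N_{21}PN_{12}\ge0.$$
The differential of $N\mapsto D^2\hat w$ is a congruence. So $\hat w$ solves an elliptic equation $\hat F(D^2\hat w)=0$.

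For $N>0$, the matrix $N^{-1}$ is $P\oplus0$ plus a function of $(R,S)$. Hence the second derivative of $\hat F$ in the $P$-directions is nonnegative when $0<N<I$. By continuity this holds when $0\le N\le I$.

Differentiate the equation twice in each $y''$-direction and sum. The $y''$-derivatives of $R$ and $S$ are first derivatives of $S$. Therefore
$$\hat F^{ij}(\operatorname{tr}S)_{ij}\le C|DS|.$$
We have $S(0)=0$. Suppose $S\not\equiv0$, and let $S_0\ge0$ be the lowest homogeneous term of its Taylor series. Comparing lowest-order terms gives $\hat F^{ij}(0)(\operatorname{tr}S_0)_{ij}\le0$. This contradicts the strong maximum principle at $0$.

So $S\equiv0$, and $\hat w(0,y'')\equiv0$. Thus $w$ has a zero $(y',y'')$ for every small $y''$. The zero set of $w$ is convex, so it lies in $\ker N_q$, and $y'=0$. Finally, $\{w=0\}=\{v=0\}$. ∎

## 5. Rigidity

**Theorem 4.** *Let $E\in\mathcal E$. If an $E$-solution $v$ has a regular point $X$, then $v_X$ is a form.*

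Theorem 1 follows at once. By Lemma 3(b), $u$ is an $E_I$-solution, and every point of twice differentiability is regular.

We begin with two observations about an $E$-solution $v$.

**(O1)** Suppose $E$ contains a regular form $q$ with $V(q)=V(v)$ and $K(q)\subset K(v)$. Then every Alexandrov point of $v$, relative to the affine hull of its domain, is regular. Indeed, the tangent form there is at most $Lq$ for some $L$, and Lemma 2(c) applies.

**(O2)** If $v$ has a regular point, then the face of $v$ contains a regular form, so (O1) and its dual apply. Indeed, the tangent form lies in the closure of that face, so the set $U$ of Lemma 2 contains the face.

*Proof of Theorem 4.* Suppose the theorem is false. Let $\mathcal C$ be the class of counterexamples $(E,v)$ with $d(v)=d$ minimal. Then $d\ge1$. The class is invariant under recentring, rescaling and linear changes. Duality maps it onto the corresponding class for the dual indices.

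For $(E,v)\in\mathcal C$, let $\bar f$ be the restriction of $\Phi$ to the face of $v$. By homogeneity, $\bar f$ is determined by $E$.

### Step 1. There are no rays

*If $(E,v)\in\mathcal C$ and $v$ is centred, then $\bar v$ vanishes on no ray from the origin.*

Suppose $v(te)=0$ for all $t\ge0$, where $0\ne e\in Y$. The envelopes $w_v(\cdot+te)$ decrease as $t\to\infty$. So $v(\cdot+te)\to g$, where $g\le v$ is a centred $E$-solution with
$$V(g)=V(v),\qquad K(g)\supset K(v)+\mathbb Re.$$
By (O2) and (O1), $g$ has a regular point. Since $d(g)<d$, the function $g$ is a form, necessarily regular.

By Lemma 2(d), $\mathcal M^-(D^2(w_v-w_g))\le0$ a.e. Also $w_v-w_g\ge0$, with equality at $0$. The strong maximum principle gives $v=g$, a contradiction.

Consequently the sublevel sets of $\bar v$ are bounded. Dually, $0$ is an interior point of $\operatorname{dom}\bar v$.

### Step 2. Tangent forms do not degenerate

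*Let $(E,v)\in\mathcal C$, and let $q$ be a tangent form of $v$ with $(E,q)\in\mathcal R_\Lambda$. Then $q$ lies in the face of $v$, and*
$$(C_0\Lambda)^{-1}I\le\bar q\le C_0\Lambda I, \tag{8}$$
*where $C_0$ is uniform over $\mathcal C$.*

Take $\eta_0$ from Lemma 4 with $\Lambda=1$. Let $\mathcal N$ be the set of triples $(E,v,q)$ such that $(E,v)\in\mathcal C$, $v$ is centred with tangent form $q$ at the origin, $(E,q)\in\mathcal R_1$, and
$$\sup_{B_1}|w_v-w_q|=\eta_0.$$

Every regular point $X$ of a member of $\mathcal C$ yields such a triple. First change coordinates so that $(E,q)\in\mathcal R_1$. The supremum for $v_{X,r}$ is continuous in $r$ and tends to $0$ with $r$. If it stayed below $\eta_0$, Lemma 4(a) with $r\to\infty$ would give $D^3w_v=0$.

The set $\mathcal N$ is compact. By Lemmas 3 and 4, a limit $v$ is a solution with regular tangent form $q$ at the origin, and $v\ne q$. So $v$ is a counterexample, and $d$ cannot drop. By Step 1, the sets $\{\bar v=0\}$ are therefore uniformly bounded on $\mathcal N$.

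Now let $v$ be centred at a regular point, and suppose there is $0\ne e\in K(q)\cap Y(v)$. Let $[0,t_*)$ be the maximal interval on which $(te,0)$ is a regular point of $G_v$. Lemma 5 gives $t_*>0$, and Step 1 gives $t_*<\infty$.

For $0<t<t_*$, normalize at $(te,0)$ to obtain $v^t=r^{-2}v(te+rT\,\cdot)$ in $\mathcal N$. Let $e_t\ne0$ be the projection of $(rT)^{-1}e$ onto $Y(v^t)$. Then
$$v^t(se_t)=0\qquad\text{for }-t\le s<t_*-t.$$
The envelope of $v^t$ is analytic in $B_{1/2}$, and all points there are regular. So it vanishes on $\mathbb Re_t\cap B_{1/2}$, and $(t_*-t)|e_t|\ge\frac12$ by maximality. Hence $|te_t|\to\infty$ as $t\to t_*$. This contradicts the uniform bound on zero sets.

Thus $K(q)=K(v)$, and dually $V(q)=V(v)$. So $d(q)=d$ throughout the compact set $\mathcal N$. This proves (8) for $\Lambda=1$. A linear change gives the general case.

It follows that near a regular point $\bar v$ is analytic, with Hessian $M>0$ and $\bar f(M)=1$. Moreover,
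$$\bar f(M+P)\ge1+c_0\min\{1,|M^{-1/2}PM^{-1/2}|\}\qquad(P\ge0), \tag{9}$$
with $c_0$ uniform. To see this, note that (9) is invariant under linear changes. So we may assume $(E,M)\in\mathcal R_1$, and then it follows from (8) and Lemma 2(a),(b).

### Step 3. Sections

For centred $v$ put $Z_v=\{\bar v\le1\}\subset Y$. Let $\mathcal K$ be the set of triples $(E,v,q)$ such that:

- $(E,v)\in\mathcal C$, $v$ is centred, and $(E,q)\in\mathcal R_1$;
- $q$ lies in the face of $v$, and $I/C_0\le\bar q\le C_0I$;
- $Z_v\subset B_R$, and $Z_v$ contains some ball of radius $1/R$.

*For a uniform $R$, every centred member of $\mathcal C$ can be put in $\mathcal K$ by a linear change.*

By Step 1, $Z_v$ is a convex body. Let $J$ be the form defining its John ellipsoid. In coordinates where $J=I$, both $\bar v$ and $\bar v^*$ take values in $[0,1]$ on balls of fixed radius. So each has an Alexandrov point with bounded Hessian. By (O2), this gives regular points with Hessians
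$$M_1\le CJ\le C^2M_2.$$
Now choose coordinates with $(E,M_2)\in\mathcal R_1$. By Lemma 2(c) and (8), $M_1\approx I\approx M_2$. Hence $J\approx I$, as claimed.

Along a convergent sequence in $\mathcal K$ the spaces $V,K$ converge, so after rotations we may take them constant. The limit $v$ has the same face as the limit $q$. By (O1), it either belongs to $\mathcal C$ or is a form. In both cases $0$ is interior to $\operatorname{dom}\bar v$. By compactness there is therefore a uniform $c>0$ with
$$B_c\subset Z_v\subset B_R\qquad\text{on }\mathcal K. \tag{10}$$

So $-(c/R)Z\subset Z$ for every section $Z=\{\bar v_X\le h\}$ of every member of $\mathcal C$. Let $h\to\infty$. We find that $x+(c/R)(x-x')\in\operatorname{dom}\bar v$ whenever $x,x'$ are interior points of the domain. Hence $\bar v$ is finite on $Y$.

By compactness, the functions $\bar v$ in $\mathcal K$ are locally uniformly bounded, hence locally uniformly Lipschitz. Define
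$$\omega(r)=\sup\{\bar v(z):(E,v,q)\in\mathcal K,\ |z|\le r\}.$$
Then $\omega(r)\to0$ as $r\to0$.

Let $v$ be in $\mathcal K$, and let $X$ lie over a point of $Z_v$. Then $\bar v_X\le1$ on a fixed ball about $0$. So the linear change putting $v_X$ in $\mathcal K$ induces a map on $V/K$ with uniformly bounded inverse. Thus, for a uniform $C_1\ge2$,
$$\bar v_X(z)\le\omega(C_1|z|). \tag{11}$$

### Step 4. The bound $\omega(r)\le Cr^2$ for $r\le1$

Suppose this fails. Choose record values of the sequence $C_1^{2i}\omega(C_1^{-i})$. This gives $r_j\to0$ such that, with $t_j=C_1^2\omega(r_j)$,
$$\omega(C_1r_j)\le t_j,\qquad t_j\to0,\qquad r_j^2=o(t_j).$$
Choose $(E_j,v_j,q_j)\in\mathcal K$ and $|z_j|\le r_j$ with $\bar v_j(z_j)\ge\omega(r_j)/2$. Pass to a limit $(E,v,q)$. We work in the fixed space $Y$ and drop the bars on $v_j$ and $v$. Put
$$W_j=\tfrac12\big(v_j(\cdot+z_j)+v_j(\cdot-z_j)\big).$$
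By (11),
$$0\le W_j-v_j\le t_j\ \text{ on }Z_{v_j},\qquad W_j(0)\ge t_j/(4C_1^2). \tag{12}$$

*The singular set.* Let $\Sigma$ be the set of $x\in\overline B_R$ over which $v$ has no regular point. It is compact by Step 2. The dual of (O1) gives $|\partial v(\Sigma)|=0$.

Fix a small $\varepsilon>0$. Choose open sets $\Sigma\subset O'\Subset O\Subset B_{R+1}$ with $|\partial v(\overline O)|<\varepsilon^d$. By weak continuity of Monge–Ampère measures, $|\partial v_j(O)|<\varepsilon^d$ for large $j$.

*Away from $\Sigma$.* Let $x\in\overline B_R\setminus\Sigma$ and $M=D^2v(x)$. By Lemma 2(c), the pairs $(E_j,M/\bar f_j(M))$ lie in a fixed $\mathcal R_\Lambda$. Any limit of these forms is a positive multiple of $M$ lying in $E$, so it equals $M$.

Lemma 4(a), at a small fixed scale, now gives $C^2$ convergence of the envelopes near $x+Dv(x)$. So $D^2v_j$ is uniformly bounded near $x$. By a finite covering,
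$$W_j-v_j\le C_\varepsilon r_j^2=o(t_j)\qquad\text{on }\overline B_R\setminus O'. \tag{13}$$

*Near $\Sigma$.* Let $\chi_j$ be the convex function on $B_{R+1}$ with zero boundary values whose Monge–Ampère measure is that of $v_j$ restricted to $O$. Alexandrov's estimate gives $-C\varepsilon\le\chi_j\le0$.

Comparing absolutely continuous parts, $\det D^2\chi_j=\det D^2v_j>0$ a.e. in $O$. So $D^2\chi_j$ has an eigenvalue at least $1$ relative to $D^2v_j$. Put
$$U_j=W_j+\frac{2t_j}{c_0}\,\chi_j(\cdot+z_j).$$
By concavity and (9), for large $j$,
$$\bar f_j(D^2U_j)\ge\tfrac12(1+4t_j)+\tfrac12=1+2t_j\qquad\text{a.e. in }O'. \tag{14}$$

*Comparison.* Consider $U_j-(1+t_j)v_j$ on $Z_{v_j}$. By (12) and (13), it is at most $0$ on the boundary and at most $o(t_j)$ outside $O'$. At the origin it is at least $t_j/(8C_1^2)$, if $\varepsilon$ was chosen small. So its maximum is attained only in $O'\cap\operatorname{int}Z_{v_j}$.

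Mollifying the convex function $U_j$ preserves an interior maximum. By concavity it also preserves (14). Hence $v_j$ is touched from below by a quadratic with Hessian $P>0$ and $\bar f_j(P)>1$.

After decreasing $P$ slightly, a quadratic with Hessian $P^{-1}$ touches $v_j^*$ strictly from above. Jensen's lemma gives an Alexandrov point of $v_j^*$ with $D^2v_j^*\le P^{-1}$. This is a regular point with Hessian $M\ge P$. Then $1=\bar f_j(M)\ge\bar f_j(P)>1$, a contradiction.

### Step 5. Conclusion

Let $(E,v)\in\mathcal C$ with $v$ centred. Let $X$ be a regular point with Hessian $M$, and let $r>0$. Put $v_{X,r}$ in $\mathcal K$.

By Step 4, the transformed Hessian at the origin is at most $CI$. By Lemma 2(c) and (8), it is comparable to $I$. So, by (10), the section $\{\bar v_X\le r^2\}$ is comparable to the ellipsoid $\{Mz\cdot z\le r^2\}$. Since $r$ is arbitrary,
$$C^{-1}Mz\cdot z\le\bar v_X(z)\le CMz\cdot z\qquad\text{for all }z\in Y.$$

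For two regular points $X,X'$, the difference $\bar v_X-\bar v_{X'}$ is affine. So the Hessians at all regular points are mutually comparable. Regular points lie over almost every $x$, so $\bar v\in C^{1,1}(Y)$ with bounded Hessian.

Define $F(P)=\inf_M\operatorname{tr}(D\bar f(M)P)$, where $M$ ranges over these Hessians. The operator $F$ is concave. It is uniformly elliptic, by (9) and the identity $\operatorname{tr}(D\bar f(M)M)=1$. By concavity and homogeneity of $\bar f$, we have $F(D^2\bar v)=1$ a.e., hence in the viscosity sense.

The Evans–Krylov estimate on $B_r$, with $r\to\infty$, shows that $\bar v$ is quadratic. This contradiction proves Theorem 4. ∎

## 6. Proofs of Theorems 3 and 2

Let $u$ be finite and convex on $\mathbb R^n$. To a triple $(X,M,r)$, with $X\in G_u$, $M\in E_I$ finite and $r>0$, associate
$$A=H(M)^{-1/2},\qquad v=u_{X,r}\circ A,\qquad q=M\circ A,\qquad b=|H(M)|.$$
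Then $(E_A,q)\in\mathcal R_1$. By (2), $b\ge c$, and an upper bound for $b$ bounds $A^{\pm1}$. Fix a small $\eta=\eta(n)$. Call the triple *flat* if $|w_v-w_q|\le\eta$ in $B_1$.

Let $e$ be a top unit eigenvector of $M$. Then $Ae=b^{-1/2}e$ and $w_q(\pm e)\ge\frac14$. Taking second differences and using $w_v\le v$, we obtain
$$|w_v-w_q|\le\tfrac1{16}\text{ in }B_1\text{ modulo an affine function}\ \Longrightarrow\ \max_{|z|\le r/\sqrt b}u_X(z)\ge\frac{r^2}8. \tag{15}$$

### Proof of Theorem 3

We may assume that $u$ solves (1) near $\overline B_2$, and we prove analyticity at $0$. Extend $u|_{\overline B_2}$ to a Lipschitz convex function on $\mathbb R^n$. By strict convexity,
$$(x'-x)\cdot(p'-p)\ge h_0>0$$
for points of $G_u$ with $|x|\le1$ and $|x'|\ge2$. This pairing is invariant under linear changes. So for any triple with $|x|\le1$ we have $D^2w_v\in E_A$ a.e. in $\{|y|<\sqrt{h_0}/r\}$.

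Let $X$ be an Alexandrov point over $B_1$, with Hessian $M$. We claim that $(X,M,r)$ is flat for all $r\le r_0$, with $r_0<\sqrt{h_0}$ independent of $X$. Otherwise there are such triples with $r_j\to0$ and $\sup_{B_1}|w_{v_j}-w_{q_j}|=\eta$. By Lemmas 3 and 4, a limit $v$ is an $E$-solution with regular tangent form $q\ne v$ at the origin. This contradicts Theorem 4.

Since $u$ is Lipschitz, (15) with $r=r_0$ bounds $b$, and hence $A^{\pm1}$. Let $S\subset G_u$ be the closure of the set of these Alexandrov points. Flatness at scale $r_0$ passes to the limit, so every point of $S$ is regular.

Near a point of $S$ over $B_1$, the analytic function $\det(I-D^2w_u)$ is not identically zero. Where it is nonzero, $u$ is analytic. So $S$ contains a neighbourhood in $G_u$ of each of its points over $B_1$.

Take $(0,p)\in S$, and suppose $D^2w_u(p)e=e$ for some $e\neq0$. By the dual of Lemma 5, $(0,p+te)\in S$ for small $t$. Since $S$ is closed and $w_u$ is analytic near $S$, this continues for all $t$. That is impossible for a Lipschitz function. Hence $D^2w_u(p)<I$, and $u$ is analytic near $0$. ∎

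### Proof of Theorem 2

**1. Extension.** We may assume the compact set lies in $B_1$. The limit
$$\kappa(e)=\lim_{t\to\infty}u(x+te)/t\in(-\infty,\infty]$$
is independent of $x$. It is sublinear and lower semicontinuous, because $u$ is convex on every half-space missing $B_1$, and any two directions are recession directions of one such half-space. So $\kappa$ is the support function of a nonempty closed convex set. After subtracting a linear function from $u$ and rotating, there are two cases.

*Case 1: $\kappa(\pm e_n)=0$.* Then $u(x',x_n)$ is independent of $x_n$ for $|x'|>1$. As $x_n\to\pm\infty$, it decreases to finite convex functions $u^\pm(x')$. These are entire viscosity solutions, so they are quadratic by Theorem 1. They agree for $|x'|>1$, so $u^+=u^-$.

In $\{|x_n|>1\}$ we have $u\ge u^+$, with equality for $|x'|>1$. Since $Df(D^2u^+)>0$, Hopf's barrier argument gives $u=u^+$ there. This proves the theorem in Case 1.

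*Case 2: $\kappa(e)\ge c|e|$.* Then $u\to\infty$ at infinity. Choose $L>\max_{2\le|x|\le3}u$. The function $\max\{u-L,0\}$ on $\{|x|\ge2\}$ extends by zero to a convex function on $\mathbb R^n$.

So from now on $u$ is finite, convex and coercive on $\mathbb R^n$, $\min u=0$, and (1) holds outside a closed ball. Let $\mathcal B$ be the compact part of $G_u$ over this ball.

**2. The error is confined to a slab.** For a triple put $\tau=\sqrt b/r$. Let $e$ be a top unit eigenvector of $M$. The coordinate $y$ on $G_v$ satisfies
$$y\cdot e=r^{-1}\big(b^{1/2}x\cdot e+b^{-1/2}p\cdot e\big)+\text{const},$$
where $(x,p)\in G_u$. Since $b\ge c$, the image of $\mathcal B$ lies in a slab of width $C\tau$. So, with $C_*$ depending only on $u$,
$$\int_{B_s}\operatorname{dist}(D^2w_v,E_A)^n\le C_*\tau s^{n-1}\qquad(s>0). \tag{16}$$
The same holds for $v=r^{-2}u(x_0+rA\,\cdot)$. By Lemma 3, limits with $\tau\to0$ are $E$-solutions.

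**3. Flat triples exist with $\tau$ arbitrarily small.** Let $\{x:\frac12M_h(x-x_h)\cdot(x-x_h)\le h\}$ be the John ellipsoid of $\{u\le h\}$. As $h\to\infty$, we have $|M_h|/h\to0$. We claim that $f(M_h)\approx1$.

The function $\tilde u=h^{-1}u(x_h+\sqrt h\,M_h^{-1/2}\,\cdot)$ and its conjugate are bounded on fixed balls. So each has Hessian at most $CI$ on a subset of fixed measure of such a ball.

The $x$-projection of $\mathcal B$ shrinks to diameter zero in these coordinates. So some element of $E_I$ is at most $CM_h$. This gives $f(M_h)\ge c$ and $|M_h|\ge c$. The $p$-projection of $\mathcal B$ then lies in a slab of width $C(h|M_h|)^{-1/2}\to0$. So some element of $E_I$ is at least $cM_h$, and $f(M_h)\le C$.

Take $M=M_h/f(M_h)$ and $r=\sqrt h$, so that $\tau\to0$. Put $v_h=h^{-1}u(x_h+rA\,\cdot)$ and $q_h=M\circ A$. Then
$$0\le v_h\le1\ \text{ on }\{q_h\le c\},\qquad q_h\le C(1+v_h)^2.$$
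Hence a subsequential limit $(E,v,q)$ has $V(v)=V(q)$ and $K(q)\subset K(v)$. By (O1) and Theorem 4, $v$ is, after recentring, a form $q'\in E$ with $q'\le Lq$ for some $L$. Recentring the $v_h$, we obtain triples with $\tau_j\to0$ and $u_{X_j,r_j}\circ A_j\to q'$.

Now choose definite $q_j'\in E_{A_j}$ tending to $q'$, and put $M_j'=q_j'\circ A_j^{-1}$. By Lemma 2(c),
$$H(M_j)/\Lambda'\le H(M_j')\le\Lambda'H(M_j).$$
So $(A_j^{-1}A_j')^{\pm1}$ is bounded. Since $q'$ is invariant under quadratic rescaling, for each fixed $\lambda\ge1$ and large $j$,
$$(X_j,M_j',\lambda r_j)\text{ is flat},\qquad\tau_j'\le\sqrt{\Lambda'}\,\tau_j/\lambda. \tag{17}$$

**4. Flatness propagates to larger scales.** Consider flat triples with $M_j$ definite and $\tau_j\to0$. By (16), Lemma 4(a) and Theorem 4, a subsequence of $v_j$ tends to a form $q'$ within $C\eta\le\rho$ of $\lim q_j$. So (17) holds again, now with $\Lambda'=\Lambda'(n)$. Take $\lambda=2\sqrt{\Lambda'}$.

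Arguing by contradiction, there is $\tau_0>0$ with the following property. Every flat triple $(X,M,r)$ with $M$ definite and $\tau\le\tau_0$ has a flat successor $(X,M',\lambda r)$ with $M'$ definite and $\tau'\le\tau/2$. We thus obtain flat triples $(X,M_i,r_i)$ with $X$ fixed, $r_i\to\infty$ and $\tau_i\to0$.

**5. The ellipsoids stay bounded.** By (16), Lemma 4(b) applies to $v_i$ with $s_0=C_*\eta^{-n}\tau_i$. So the hypothesis of (15) holds for $(X,M_i,r)$ with $r=s_0r_i=C_*\eta^{-n}\sqrt{b_i}$. Therefore
$$\tfrac18C_*^2\eta^{-2n}\,b_i\le\max_{|z|\le C_*\eta^{-n}}u_X(z).$$
Hence $b_i$ and $A_i^{\pm1}$ are bounded. By part 4, a subsequence of $u_{X,r_i}$ tends to a form $q$ that is regular for $E_I$.

Replace $u$ by $u_X$, and write $w=w_u$. Choose $R_1>0$ with $\int\operatorname{dist}(D^2w,E_I)^n\le R_1^n$. Given a large $r$, apply Lemma 4(b) to $u_{X,r_i}$ with $i$ large, flatness $R_1/r$, and $s_0=r/r_i$. This gives
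$$|w-w_q|\le Cr\quad\text{in }B_r,\text{ modulo an affine function}. \tag{18}$$

If $N_qe=e$ for a unit vector $e$, then (18) gives $w_{u^*}(re)+w_{u^*}(-re)\le Cr$. But $w_{u^*}$ is the conjugate of a finite function, so it is superlinear. Hence $q$ is a finite form $M_\infty\in E_I$. By (2), $M_\infty\in\Gamma_k$ and $f(M_\infty)=1$.

Apply Lemma 4(a) on the balls $B_{|y|/2}(y)$. It shows that $u$ is analytic outside a ball, and that $\varphi=u-\frac12M_\infty x\cdot x$ satisfies
$$D^2\varphi=O(|x|^{-1}),\qquad D^3\varphi=O(|x|^{-2}).$$

**6. The expansion.** Put $a=Df(M_\infty)$ and $\tilde a=\int_0^1Df(M_\infty+tD^2\varphi)\,dt=a+O(|x|^{-1})$. Near infinity,
$$\operatorname{tr}(\tilde aD^2\varphi)=0,\qquad g:=\operatorname{tr}(aD^2\varphi)=O(|D^2\varphi|^2).$$
Cut $\varphi$ off inside a ball so that it is smooth on $\mathbb R^n$. Let $\mathcal G$ be the fundamental solution of $\operatorname{tr}(aD^2\,\cdot)$.

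Since $g=O(|x|^{-2})$, the potential $\int(\mathcal G(x-z)-\mathcal G(z))g(z)\,dz$ is $O(\log|x|)$. By Liouville's theorem, $\varphi$ is affine up to $O(\log|x|)$. Schauder estimates then give $D^2\varphi=O(|x|^{-2}\log|x|)$, so $g=O(|x|^{-7/2})$. Thus $\mathcal G*g\to0$ at infinity, and $\varphi-\ell\to0$ for some affine $\ell$.

Finally, use the generalized symmetric barrier
$$\Psi=\varrho^{2-n}-\varrho^{3/2-n},\qquad\varrho^2=a^{-1}x\cdot x.$$
Near infinity it is positive, and
$$\operatorname{tr}(\tilde aD^2\Psi)=-\tfrac12\big(n-\tfrac32\big)\varrho^{-n-1/2}+O(\varrho^{-n-1})<0.$$
The maximum principle gives $|\varphi-\ell|\le C\Psi$. This is the asserted expansion, with $Q=\frac12M_\infty x\cdot x+\ell$.

Suppose $M_\infty e=0$ for some $e\neq0$. On each distant line parallel to $e$, the function $u-Q$ is convex and tends to $0$ at both ends, so it vanishes. By analyticity, $u=Q$ outside a ball. ∎
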